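\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage{enumerate}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A Maurey--Pisier theorem for Fourier type]
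{A Maurey--Pisier theorem for Fourier type and the converse to Peetre's embedding theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper we identify the finite-dimensional subspaces which are responsible for the Fourier type of a Banach space. Let $r$ be the supremum of the Fourier types of an infinite-dimensional space $X$. We prove that for all $N$ and $\eps>0$ there are $x_1,\dots,x_N\in X$ such that
\[(1-\eps)\Big\|\sum_{n=1}^N c_n e^{2\pi i n\cdot}\Big\|_{L^{r'}(\T)}\leq \Big\|\sum_{n=1}^N c_nx_n\Big\|\leq \|c\|_{\ell^r},\qquad c\in\C^N.\]
This is the analogue for Fourier type of the Maurey--Pisier theorem, and the case $r=1$ is Bourgain's theorem. As an application we show that the exponent in Peetre's embeddings between real and complex interpolation spaces is optimal in every infinite-dimensional Banach space. We also find the optimal exponent under type and cotype conditions, which solves a problem of Veraar and Weis.
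\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ has Fourier type $s\in[1,2]$ if it satisfies the Hausdorff--Young inequality
\begin{equation}\label{eq:HY}
\Big\|\sum_{n} e^{2\pi i n\cdot}x_n\Big\|_{L^{s'}(\T;X)}\leq C\Big(\sum_n\|x_n\|^s\Big)^{\frac1s}
\end{equation}
for all finite sequences in $X$. This condition governs the exponents in
\begin{itemize}
\item interpolation theory (the comparison of the real and the complex method \cite{Pee69}),
\item harmonic analysis (multiplier theorems and weighted Fourier inequalities \cite{DV21,GW03}),
\item evolution equations (stability of semigroups \cite{WW96}).
\end{itemize}
We write $r(X)$ for the supremum of the Fourier types of $X$, and $p(X)$ and $q(X)$ for the corresponding indices for Rademacher type and cotype.

The last two indices have a geometric meaning. By the theorem of Maurey and Pisier \cite{MP76}, which builds on Krivine's theorem \cite{Kri76}, an infinite-dimensional space $X$ contains $\ell^{p(X)}_N$ and $\ell^{q(X)}_N$ almost isometrically for all $N$. For Fourier type a geometric description is known at the two ends of the scale. Fourier type $2$ characterizes Hilbert spaces by Kwapie\'n's theorem \cite{Kwa72}. Bourgain \cite{Bou82,Bou88} proved that $r(X)=1$ if and only if $X$ contains the spaces $\ell^1_N$ uniformly. For Banach lattices one has $r(X)=\min\{p(X),q(X)'\}$ (see \cite{GKT96}), but in general $r(X)$ cannot be read off from the $\ell^p_N$-subspaces of $X$. As far as we know, no description of the intermediate values of $r(X)$ in terms of subspaces was available. General references on Fourier type are \cite{GKKT98,HNVW1,HNVW3,PW98}.

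Our main result gives such a description (see Theorem \ref{thm:main}). For $r=r(X)$, the space $X$ contains, almost isometrically and in every dimension, a norm $\|\cdot\|$ which lies between the two sides of the \emph{scalar} Hausdorff--Young inequality:
\begin{equation}\label{eq:sandwich}
\Big\|\sum_{n=1}^N c_n e^{2\pi i n\cdot}\Big\|_{L^{r'}(\T)}\leq \|c\|\leq \|c\|_{\ell^r},\qquad c\in\C^N.
\end{equation}
Such norms obviously rule out every Fourier type larger than $r$. The theorem says that they are the only obstruction. No assumption is made on $X$, and the supremum $r(X)$ need not be attained. An analogous result holds for Walsh type (see Theorem \ref{thm:finite}).

The proof has three parts. First we express $r(X)$ through the growth of the Fourier transforms of the groups $\Z_m^k$ on $\ell^2(\Z_m^k;X)$. Averaging an extremal function over translations, modulations and permutations then gives an invariant norm, but this norm lives in $L^2(\Omega;X)$ and not in $X$. The second and main step is to bring it back to $X$. We add subexponentially many independent copies. This is too few to affect the growth rate, but enough to make the norm concentrate at the intermediate stages of the fast Fourier transform. Finally we remove the subexponential errors by means of joint approximate eigenvectors. The last idea is taken from Lemberg's proof \cite{Lem81} of Krivine's theorem. For earlier uses of concentration and of tensor powers in connection with $\ell^p$-norms see \cite{AM85} and \cite{AN11}.

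As an application we consider the embeddings
\begin{equation}\label{eq:Peetre}
(X_0,X_1)_{\theta,s}\hookrightarrow[X_0,X_1]_\theta\hookrightarrow(X_0,X_1)_{\theta,s'},\qquad\theta\in(0,1),
\end{equation}
which Peetre \cite{Pee69} proved for spaces $X_0,X_1$ of Fourier type $s$. Veraar and Weis \cite[Theorem 5.6]{VW15} showed that for the couple $(X,D(A))$, where $A$ has a bounded $H^\infty$-calculus, $s$ and $s'$ can be replaced by the type and the cotype of $X$. They asked whether this remains true for arbitrary couples \cite[Problem 5.8]{VW15}. It does if the complex method is replaced by the Gaussian one (see \cite{KLW23,SW06}). We show that for the complex method nothing better than Fourier type is possible in any space: every infinite-dimensional $X$ has a subspace from which one can form a couple such that both embeddings in \eqref{eq:Peetre} fail for all $s>r(X)$ (see Theorem \ref{thm:Peetre}). For the class of all couples of type $p>1$ and cotype $q<\infty$, the critical exponent turns out to be given by $\frac1s=\min\{1,\frac12+\frac1p-\frac1q\}$ (see Corollary \ref{cor:VW}).

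\section{Preliminaries}

All Banach spaces are complex. We write $\T=\R/\Z$ and $\chi(t)=e^{2\pi it}$. For type, cotype and UMD spaces we refer to \cite{HNVW1,HNVW2}, and for interpolation to \cite{BL76}. We put
\[p(X)=\sup\{p: X\text{ has type }p\},\qquad q(X)=\inf\{q: X\text{ has cotype }q\}.\]
A normed space is \emph{finitely representable} in $X$ if each of its finite-dimensional subspaces embeds into $X$ with distortion arbitrarily close to $1$. The norm of a random variable in $L^\tau(\Omega;X)$ is denoted by $\|\cdot\|_\tau$.

\begin{facts}\label{facts}
We need the following known results.
\begin{enumerate}[(a)]
\item Inequality \eqref{eq:HY} is equivalent to the boundedness of the Fourier transform from $L^s(\R;X)$ to $L^{s'}(\R;X)$. It implies Fourier type $s_1$ for $1\le s_1<s$, as well as type $s$ and cotype $s'$ (see \cite{HNVW1,HNVW2}).
\item If $X$ is infinite-dimensional, then $\ell^{q(X)}$ is finitely representable in $X$ (see \cite{MP76}, and also \cite{Lem81,Mau03}).
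\item The Dirichlet kernel $D_N(t)=\sum_{n=1}^N\chi(nt)$ satisfies, for $r\in[1,2]$ and $N\geq2$,
\begin{gather*}
\|D_N\|_{L^{r'}(\T)}\gtrsim N^{\frac1r},\\
\|D_N\|_{L^r(\T)}+\sup_{t\in\T}\Big(\frac1N\sum_{a=1}^N\big|D_N(t-\tfrac aN)\big|^r\Big)^{\frac1r}\lesssim N^{\frac1{r'}}\log N.
\end{gather*}
\end{enumerate}
\end{facts}

Let $m\ge 2$ and $G=\Z_m^k$. For $f:G\to X$ let
\[\F f(b)=\sum_{a\in G}\chi(a\cdot b/m)f(a),\qquad b\in G.\]
The spaces $\ell^s(G;X)$ are taken with respect to counting measure, and the spaces $L^s(G;X)$ with respect to the uniform probability measure. Let $\psi_m(k)$ be the norm of
\[\F:\ell^2(\Z_m^k;X)\to L^2(\Z_m^k;X).\]
Then $1\leq\psi_m(k)\leq m^{k/2}$, and $\psi_m(k+l)\leq\psi_m(k)\psi_m(l)$ by Fubini's theorem. We can therefore define $r_m=r_m(X)\in[1,2]$ by $m^{1/r_m-1/2}=\lim_k\psi_m(k)^{1/k}$. For all $\delta>0$ and $k\ge0$ one has
\begin{equation}\label{eq:psi}
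m^{k(\frac1{r_m}-\frac12)}\leq\psi_m(k)\leq C_\delta\, m^{k(\frac1{r_m}-\frac12+\delta)}.
\end{equation}

\section{General results for finite Fourier transforms}

The aim of this section is to show that the numbers $r_m$, which are defined by $L^2$-estimates, control the Hausdorff--Young inequalities.

For finite sets $A,B$ and a kernel $K:A\times B\to\C$ let
\[\|K\|_X=\sup\Big|\sum_{a\in A,\,b\in B}K(a,b)\lb f(a),g(b)\rb\Big|,\]
where $f$ and $g$ take values in the unit balls of $X$ and $X^*$. This quantity does not change if rows or columns are multiplied by unimodular numbers. If $K$ is cut into blocks, it is at most the sum of the norms of the blocks. For a map $\alpha$ on a finite set, $E(\alpha)$ denotes the number of pairs $(a,\tilde a)$ with $\alpha(a)=\alpha(\tilde a)$.

\begin{lemma}\label{lem:kernel}
Let $\alpha$ and $\beta$ be maps on $A$ and $B$ respectively.
\begin{enumerate}[$(1)$]
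\item If they take values in $[-1,1]$, then $\|\chi(\alpha(a)\beta(b))K(a,b)\|_X\leq e^{2\pi}\|K\|_X$.
\item If they take values in $\Z_m^j$, then
\[\|\chi(\alpha(a)\cdot\beta(b)/m)\|_X\leq m^{j/2}\psi_m(j)\,(E(\alpha)E(\beta))^{1/2}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), expand the exponential in its power series and absorb $\alpha^l$ and $\beta^l$ into $f$ and $g$. For (2), sum $f$ and $g$ over the fibres of $\alpha$ and $\beta$. The resulting functions on $\Z_m^j$ have $\ell^2$-norms at most $E(\alpha)^{1/2}$ and $E(\beta)^{1/2}$, and $\F$ has norm $m^{j/2}\psi_m(j)$ on $\ell^2(\Z_m^j;X)$.
\end{proof}

In the next lemma a random automorphism is used to spread out arbitrary subsets of the group. The digit expansion in the second case is the one behind the approximate fast Fourier transform (see \cite{Cop94}).

\begin{lemma}\label{lem:restricted}
Let $m$ and $P$ be primes, $G=\Z_P^k$ and $s>1$. Assume one of the following:
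\begin{enumerate}[$(1)$]
\item $P=m$ and $\frac1s>\frac1{r_m}$;
\item $k=1$ and $\frac1s>\frac1{r_m}+\frac{2\pi}{\log m}$.
\end{enumerate}
Then for all $A,B\subseteq G$ the kernel $K(a,b)=\chi(a\cdot b/P)$ on $A\times B$ satisfies
\[\|K\|_X\leq C\,|G|^{\frac1{s'}}|A|^{\frac1s}|B|^{\frac1s},\]
where $C$ depends only on $X$, $m$ and $s$.
\end{lemma}
\begin{proof}
Put $M_0=|A||B|/|G|$. We have to show that $\|K\|_X\leq C|G|M_0^{1/s}$. Since $\|K\|_X\leq|G|M_0$, we may assume $M_0>1$. The norm $\|K\|_X$ does not change if $A,B$ are replaced by $UA$, $(U^T)^{-1}B$ with $U\in GL_k(\Z_P)$. If $U$ is uniformly distributed and $h\neq0$, then $Uh$ and $(U^T)^{-1}h$ are each uniformly distributed on $G\setminus\{0\}$.

(1): Choose $k_1,k_3$ such that
\[m^{k_1}\leq|G|/|A|<m^{k_1+1},\qquad m^{k_3}\leq|G|/|B|<m^{k_3+1}.\]
Then $j=k-k_1-k_3\geq0$ and $m^j\leq m^2M_0$. Write $a=(a_1,a_2,a_3)$ and $b=(b_1,b_2,b_3)$ according to $k=k_1+j+k_3$. Cut $K$ into $m^{k_1+k_3}$ blocks by fixing $a_3$ and $b_1$. On each block, $K$ equals $\chi(a_2\cdot b_2/m)$ up to unimodular row and column factors. Lemma \ref{lem:kernel}(2) and the Cauchy--Schwarz inequality give
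\[\|K\|_X\leq|G|^{1/2}\psi_m(j)(E_AE_B)^{1/2}.\]
Here $E_A$ counts the pairs in $A$ which agree in the last two components, and $E_B$ counts the pairs in $B$ which agree in the first two. After applying a random $U$ we have
\[\E E_A\leq|A|+|A|^2\frac{m^{k_1}-1}{|G|-1}\leq2|A|,\]
and likewise $\E E_B\leq2|B|$. Hence $\|K\|_X\leq2|G|M_0^{1/2}\psi_m(j)$, and \eqref{eq:psi} completes this case.

(2): Identify $G$ with $\{0,\dots,P-1\}$ and choose $M=m^j$ with $M_0\leq M<mM_0$. Cut the rows into intervals of length $MP/|A|$ and the columns into intervals of length $|A|$. Since $|A|/M\geq1/m$, the number of blocks is at most
\[\lceil|A|/M\rceil\,\lceil P/|A|\rceil\leq2(m+1)P/M.\]
On a fixed block write $a=a_0+xMP/|A|$ and $b=b_0+y|A|/M$, with $x\in[0,1)$ and $y\in[0,M)$. Up to unimodular row and column factors, $K$ equals $\chi(xy)$ on this block.

Let $x_1,\dots,x_j$ be the first $m$-adic digits of $x$, and let $\xi_i$ be the fractional part of $m^ix$. Write $y=\eta+\sum_{i=1}^jy_im^{i-1}$ with digits $y_i$ and $\eta\in[0,1)$. Since $m^{i-1}x\equiv(x_i+\xi_i)/m$ modulo $1$, we find
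\[xy\equiv x\eta+\sum_{i=1}^j\xi_i\,\frac{y_i}m+\frac1m\sum_{i=1}^jx_iy_i\pmod 1.\]
Apply Lemma \ref{lem:kernel}(1) to the first $j+1$ terms and Lemma \ref{lem:kernel}(2) to the last sum. Two rows of a block with the same digits are at distance less than $P/|A|$. Two columns with the same digits are at distance less than $|A|/M\leq P/|B|$. Summing over the blocks as before, we get
\[\|K\|_X\leq e^{2\pi(j+1)}(2(m+1)P)^{1/2}\psi_m(j)(E_AE_B)^{1/2},\]
where now $E_A$ counts the pairs in $A$ at distance less than $P/|A|$, and $E_B$ is defined similarly. After a random dilation $U$, two distinct points are at distance less than $L$ with probability at most $2L/(P-1)\leq4L/P$. Thus $\E E_A\leq5|A|$ and $\E E_B\leq5|B|$. Consequently
\[\|K\|_X\leq C_m\,P\,M_0^{1/2}M^{2\pi/\log m}\psi_m(j),\]
and we conclude with \eqref{eq:psi}.
\end{proof}

For fixed $m$ we call $s$ \emph{admissible} if $s=1$ or $1<s<r_m$.

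\begin{proposition}\label{prop:exponent}
Let $X$ be a nonzero Banach space.
\begin{enumerate}[$(1)$]
\item If $m$ is prime and $s$ is admissible, there is a constant $C_s$ such that for all $k$ and all $f:\Z_m^k\to X$,
\begin{equation}\label{eq:HYfinite}
\|\F f\|_{L^{s'}(\Z_m^k;X)}\leq C_s\|f\|_{\ell^s(\Z_m^k;X)}.
\end{equation}
\item $r_m(X)\to r(X)$ as $m\to\infty$ through the primes.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G$ and the exponent $s_0$ be as in one of the two cases of Lemma \ref{lem:restricted}, and let $\mu$ be the uniform probability measure on $G$. The lemma says that
\[\int_B\|\F f\|\,d\mu\leq C|A|^{1/s_0}\mu(B)^{1/s_0}\qquad\text{whenever }\|f(\cdot)\|\leq\one_A.\]
So for every $w:G\to X$ with $\|w(\cdot)\|\leq1$, the sublinear operator $h\mapsto\|\F(hw)\|$ is of restricted weak type $(s_0,s_0')$. It is also of type $(1,\infty)$. By the Marcinkiewicz theorem (see \cite[Chapter 4]{BS88}), $\F:\ell^s(G;X)\to L^{s'}(G;X)$ is bounded for $1\le s<s_0$, uniformly in $G$.

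In the first case of the lemma this is (1). In the second case we let $P\to\infty$ and obtain \eqref{eq:HY} from Riemann sums. Therefore
\[\frac1{r(X)}\leq\frac1{r_m}+\frac{2\pi}{\log m}.\]

For the opposite inequality, assume \eqref{eq:HY}. Given $f:\Z_m\to X$, put $Q_l(t)=\sum_{a=0}^{m-1}(a/m)^l\chi(at)f(a)$. For $0\le b<m$ and $\eta\in[0,1)$,
\[\F f(b)=\sum_{l\geq0}\frac{(-2\pi i\eta)^l}{l!}\,Q_l\Big(\frac{b+\eta}m\Big).\]
We take $L^2$-norms in $(b,\eta)$ and use $\|Q_l\|_{L^2(\T;X)}\leq Cm^{1/s-1/2}\|f\|_{\ell^2}$. This gives
\[m^{1/r_m-1/2}\leq\psi_m(1)\leq e^{2\pi}Cm^{1/s-1/2}.\]
Hence $\limsup_m1/r_m\leq1/s$ for every Fourier type $s$ of $X$.
\end{proof}

Conversely, \eqref{eq:HYfinite} implies $s\leq r_m$ by H\"older's inequality. Thus $r_m$ is the supremum of the exponents for which \eqref{eq:HYfinite} holds. In particular, $r_2$ is the supremum of the Walsh types of $X$.

\section{Embedding results for Fourier type}

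\subsection{Hausdorff--Young systems}

Let $r\in[1,2]$ and $\lambda\geq1$. We call $x_1,\dots,x_N\in X$ an \emph{$(r,\lambda)$-Hausdorff--Young system} if
\[\frac1\lambda\Big\|\sum_{n=1}^Nc_n\chi(n\,\cdot)\Big\|_{L^{r'}(\T)}\leq\Big\|\sum_{n=1}^Nc_nx_n\Big\|\leq\|c\|_{\ell^r},\qquad c\in\C^N.\]
The extreme examples, with $\lambda=1$, are the unit vectors of $\ell^r$ and the characters in $L^{r'}(\T)$.

\subsection{Statement of the main results}

\begin{theorem}[Characterization of Fourier type]\label{thm:main}
Let $X$ be an infinite-dimensional Banach space. Then $X$ contains $(r(X),\lambda)$-Hausdorff--Young systems of every length, for every $\lambda>1$. Consequently, for $s\in[1,2]$ the following are equivalent:
\begin{enumerate}[$(1)$]
\item $X$ has no Fourier type larger than $s$.
\item For some $r\leq s$ and every $\lambda>1$, $X$ contains $(r,\lambda)$-Hausdorff--Young systems of every length.
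\item For some $r\leq s$ and some $\lambda\ge1$, $X$ contains $(r,\lambda)$-Hausdorff--Young systems of every length.
\item There is a $c>0$ such that for every $N$ one can find $x_1,\dots,x_N$ in the unit ball of $X$ with
\[\inf_{t\in\T}\Big\|\sum_{n=1}^N\chi(nt)x_n\Big\|\geq cN^{\frac1s}.\]
\end{enumerate}
\end{theorem}

We will deduce this from a result on finite groups.

\begin{theorem}[Finite groups]\label{thm:finite}
Let $X$ be an infinite-dimensional Banach space, let $m$ be prime and $r=r_m(X)$. For all $n\geq1$ and $\lambda>1$ there are $x_a\in X$, $a\in\Z_m^n$, such that for all $c:\Z_m^n\to\C$,
\begin{equation}\label{eq:finite}
\frac1\lambda\|\F c\|_{L^{r'}(\Z_m^n)}\leq\Big\|\sum_{a\in\Z_m^n}c(a)x_a\Big\|\leq\|c\|_{\ell^r(\Z_m^n)}.
\end{equation}
\end{theorem}

\begin{remark}
\
\begin{enumerate}[(i)]
\item The case $m=2$ of Theorem \ref{thm:finite} is the corresponding characterization of Walsh type.
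\item If $r(X)=\min\{p(X),q(X)'\}$, then the Maurey--Pisier theorem provides one of the two extreme systems. The point of Theorem \ref{thm:main} is the case $r(X)<\min\{p(X),q(X)'\}$, where neither $\ell^{r(X)}$ nor $\ell^{r(X)'}$ is finitely representable in $X$. Proposition \ref{prop:triples} shows that this case occurs.
\item By $(1)\Leftrightarrow(4)$, the number $r(X)$ does not change if the $L^{s'}$-norm in \eqref{eq:HY} is replaced by the infimum over $\T$.
\end{enumerate}
\end{remark}

\subsection{Construction of an invariant norm}

We begin with a variance estimate. It is a variant of the self-bounding argument in \cite[Chapter 3]{BLM13}.

\begin{lemma}\label{lem:variance}
Let $Z_1,\dots,Z_J$ be independent simple $X$-valued random variables with sum $S$. Assume $\E|\lb Z_i,x^*\rb|^2\leq\sigma^2\|x^*\|^2$ for all $i$ and all $x^*\in X^*$. Then
\[\Var\|S\|\leq\big\|\max_i\|Z_i\|\big\|_2\,\big(\|S\|_2+2J\sigma\big).\]
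\end{lemma}
\begin{proof}
Let $\Delta_i=\|S\|-\|S-Z_i\|$, so that $|\Delta_i|\leq\|Z_i\|$. Choose norming functionals $x^*$ for $S$ and $x_i^*$ for $S-Z_i$, where $x_i^*$ is a function of $S-Z_i$. Then
\[\operatorname{Re}\lb Z_i,x_i^*\rb\leq\Delta_i\leq\operatorname{Re}\lb Z_i,x^*\rb.\]
The upper bound gives $\sum_i\Delta_i\leq\|S\|$. Since $x_i^*$ is independent of $Z_i$, the lower bound shows that the negative part of $\Delta_i$ satisfies $\|\Delta_i^-\|_2\leq\sigma$. By the Efron--Stein inequality \cite[Theorem 3.1]{BLM13},
\[\Var\|S\|\leq\E\sum_i\Delta_i^2\leq\E\Big[\max_i\|Z_i\|\Big(\|S\|+2\sum_i\Delta_i^-\Big)\Big].\]
It remains to apply the Cauchy--Schwarz inequality.
\end{proof}

Fix a prime $m$. Let $G_\infty$ be the group of finitely supported sequences in $\Z_m$. We regard $\Z_m^n$ as the subgroup of sequences supported in the first $n$ coordinates, and denote its indicator function by $u_n$. Let $V$ be the space of finitely supported functions $c:G_\infty\to\C$. A seminorm on $V$, or on $\C^{\Z_m^k}$, is called \emph{invariant} if it is preserved by translations, by the modulations $c(a)\mapsto\chi(a\cdot b/m)c(a)$, and by finite permutations of the coordinates.

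\begin{proposition}\label{prop:invariant}
Let $r=r_m(X)$ and assume that $X$ has cotype $q$ for some $q\in[2,r')$. Then there is an invariant norm $\nu$ on $V$ such that $(V,\nu)$ is finitely representable in $X$, $\nu(u_0)=1$, and $\nu(u_n)\geq m^{n/r}$ for all $n\geq1$.
\end{proposition}

\begin{proof}
Note that $r<2$. Fix $\tau$ with $q<\tau<r'$.

{\em Step 1}: We claim that there are functions $f_k:\Z_m^k\to X$ with
\begin{equation}\label{eq:fk}
\|f_k\|_{L^\infty}\leq1,\qquad\|\F f_k\|_{L^2}\geq m^{k/r-o(k)}\quad(k\to\infty).
\end{equation}
By \eqref{eq:psi} there is an $f$ with $\|f\|_{L^2}=1$ and $\|\F f\|_{L^2}\geq\frac12m^{k/r}$. Fix $\delta>0$ and let $g=f\one_{\{\|f\|>m^{\delta k}\}}$. Choose an admissible $s$ with $\frac1s-\frac1r<\delta(\frac2r-1)$. By \eqref{eq:HYfinite},
\[\|\F g\|_{L^2}\leq C_s\|g\|_{\ell^s}\leq C_s\,m^{k/s}m^{-\delta k(2/s-1)}=o(m^{k/r}).\]
Thus $m^{-\delta k}(f-g)$ is bounded by $1$, and for large $k$ its Fourier transform has $L^2$-norm at least $\frac14m^{k/r-\delta k}$. As $\delta$ was arbitrary, the claim follows.

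{\em Step 2}: For fixed $k$ we define a random linear map $Z:\C^{\Z_m^k}\to X$ by
\[Z(c)=\zeta\sum_{a\in\Z_m^k}c(a)\chi(a\cdot b/m)f_k(h+\pi a).\]
Here $\zeta$ is a $2m$-th root of unity, $b,h\in\Z_m^k$, and $\pi$ is a permutation of the $k$ coordinates. These four parameters are independent and uniformly distributed. The law of $Z(c)$ is symmetric, and it does not change under translations, modulations and coordinate permutations of $c$. By the orthogonality of the characters,
\begin{equation}\label{eq:weak}
\E|\lb Z(c),x^*\rb|^2\leq\|c\|_{\ell^2}^2\|x^*\|^2,\qquad x^*\in X^*.
\end{equation}

Let $0\leq j\leq k$. We fix $\zeta,h,\pi$ and apply \eqref{eq:HYfinite} on $\Z_m^j$. For every admissible $s$ we have $s'>\tau$, and hence
\[\|Z(u_j)\|_\tau\leq C_sm^{j/s}.\]
To get a lower bound, write $a=(a',a'')$ and $b=(b',b'')$ according to $k=j+(k-j)$. As a function of $b''$, the vector $Z(u_k)$ is the Fourier transform on $\Z_m^{k-j}$ of
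\[a''\mapsto\zeta\sum_{a'\in\Z_m^j}\chi(a'\cdot b'/m)f_k(h+\pi(a',a'')).\]
For each $a''$ this sum has the same law as $Z(u_j)$. Therefore
\[\|\F f_k\|_{L^2}=\|Z(u_k)\|_2\leq\psi_m(k-j)\,m^{(k-j)/2}\|Z(u_j)\|_2.\]
Together with \eqref{eq:psi} and \eqref{eq:fk}, these bounds show that there are $\eps_k\to0$, with $\eps_k\geq1/k$, such that
\begin{equation}\label{eq:levels}
m^{j/r-\eps_kk}\leq\|Z(u_j)\|_2\leq\|Z(u_j)\|_\tau\leq m^{j/r+\eps_kk},\qquad0\leq j\leq k.
\end{equation}

{\em Step 3}: Let $J=\lceil m^{k\sqrt{\eps_k}}\rceil$, and let $Z_1,\dots,Z_J$ be independent copies of $Z$. Put
\[S=Z_1+\dots+Z_J,\qquad\nu_k(c)=\|S(c)\|_2.\]
Then $\nu_k$ is an invariant seminorm. By symmetry, cotype $q$ and H\"older's inequality,
\[\nu_k(c)^2\gtrsim\E\Big(\sum_i\|Z_i(c)\|^q\Big)^{2/q}\geq J^{2/q-1}\,\E\sum_i\|Z_i(c)\|^2.\]
Thus, with a constant independent of $k$,
\begin{equation}\label{eq:sum}
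J^{1/q}\|Z(c)\|_2\lesssim\nu_k(c)\leq J\|Z(c)\|_2.
\end{equation}
Since $J=m^{o(k)}$, there are positive $\eta_k\to0$ such that $|\log_m\nu_k(u_j)-j/r|\leq\eta_kk$ for all $0\leq j\leq k$.

Let $j_k$ be an integer in $[k/2,k]$ which minimizes
\[\log_m\nu_k(u_j)-j/r+j\sqrt{\eta_k}.\]
Comparison with $j=\lceil k/2\rceil$ gives $j_k\leq\lceil k/2\rceil+2k\sqrt{\eta_k}$. In particular, $k-j_k\to\infty$. Put $N_k=\nu_k(u_{j_k})$. By minimality,
\begin{equation}\label{eq:growth}
\nu_k(u_{j_k+n})\geq m^{n/r-n\sqrt{\eta_k}}N_k,\qquad0\leq n\leq k-j_k.
\end{equation}

{\em Step 4}: For $c\in V$ and $k$ so large that $c$ is supported in $\Z_m^{k-j_k}$, define $\iota_kc$ on $\Z_m^k$ by
\[\iota_kc(a_1,\dots,a_k)=c(a_{j_k+1},\dots,a_k).\]
This is a linear combination of translates of $u_{j_k}$, with coefficients $c(a)$. So $\nu_k(\iota_kc)\leq N_k\|c\|_{\ell^1}$. By a diagonal argument we can pass to a subsequence along which
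\[\nu(c)=\lim_k\nu_k(\iota_kc)/N_k\]
exists for all $c\in V$. This is an invariant seminorm with $\nu(u_0)=1$. Since $\iota_ku_n=u_{j_k+n}$, \eqref{eq:growth} gives $\nu(u_n)\geq m^{n/r}$. Averaging over modulations isolates any single value of $c$, and hence
\[\|c\|_{\ell^\infty}\leq\nu(c)\leq\|c\|_{\ell^1}.\]

{\em Step 5}: It remains to prove finite representability. Let $\|c\|_{\ell^1}\leq1$ and write $j=j_k$. We apply Lemma \ref{lem:variance} to the random variables $Z_i(\iota_kc)$. By \eqref{eq:weak} we may take $\sigma=m^{j/2}$. By \eqref{eq:levels} and \eqref{eq:sum},
\begin{gather*}
\big\|\max_i\|Z_i(\iota_kc)\|\big\|_2\leq J^{1/\tau}\|Z(u_j)\|_\tau\leq J^{1/\tau}m^{j/r+\eps_kk},\\
\|S(\iota_kc)\|_2\leq N_k,\qquad N_k\gtrsim J^{1/q}m^{j/r-\eps_kk}.
\end{gather*}
It follows that
\[\frac{\Var\|S(\iota_kc)\|}{N_k^2}\lesssim J^{\frac1\tau-\frac1q}m^{2\eps_kk}\Big(1+J\,m^{-j(\frac1r-\frac12)+\eps_kk}\Big).\]
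The factor in parentheses is bounded, because $r<2$, $j\geq k/2$ and $J=m^{o(k)}$. The factor in front of it tends to zero, because $q<\tau$, $\eps_k=o(\sqrt{\eps_k})$ and $k\sqrt{\eps_k}\to\infty$. Therefore, along the subsequence,
\[\|S(\iota_kc)\|/N_k\to\nu(c)\quad\text{in probability.}\]

Now fix $n$ and $\delta\in(0,1)$. Take a finite $\delta$-net in the unit sphere of $\ell^1(\Z_m^n)$ which contains the unit vectors. For large $k$, some realization $R$ of the linear map $N_k^{-1}S\iota_k$ satisfies $|\|Rc\|-\nu(c)|\leq\delta$ on this net. Then $\|Rc\|\leq2\|c\|_{\ell^1}$, and so
\[\big|\|Rc\|-\nu(c)\big|\leq4\delta\|c\|_{\ell^1}\leq4\delta m^n\nu(c),\qquad c\in\C^{\Z_m^n}.\]
Since $\delta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\subsection{Proofs of the main results}

We recall a standard fact about commuting operators, together with its proof.

\begin{lemma}\label{lem:joint}
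Let $T_1,\dots,T_d$ be commuting bounded operators on a nonzero Banach space $W$. Then there are $\lambda_1,\dots,\lambda_d\in\C$ and unit vectors $v_k\in W$ such that $|\lambda_1|$ is the spectral radius of $T_1$ and $T_iv_k-\lambda_iv_k\to0$ for all $i$.
\end{lemma}
\begin{proof}
Boundary points of the spectrum are approximate eigenvalues, which gives $\lambda_1$. Suppose $\lambda_1,\dots,\lambda_i$ have been found. The joint eigenspace of $T_1,\dots,T_i$ for these values in $\ell^\infty(W)/c_0(W)$ is nonzero, closed and invariant under $T_{i+1}$. Let $\lambda_{i+1}$ be an approximate eigenvalue of the restriction of $T_{i+1}$ to it. A diagonal choice from representing sequences gives the required vectors in $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Write $H=\Z_m^n$ and $q=q(X)$.

First assume $q\geq r'$. By Facts \ref{facts}(b), $\ell^q$ is finitely representable in $X$. Testing $\F$ on the function $a\mapsto(\chi(-a\cdot b/m))_b\in\ell^q(\Z_m^k)$ gives $\psi_m(k)\geq m^{k(1/2-1/q)}$. So $r'\geq q$, and hence $q=r'$. The characters in $L^{r'}(H)$ satisfy \eqref{eq:finite} with $\lambda=1$ by the scalar Hausdorff--Young inequality, and we can transfer them to $X$.

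From now on assume $q<r'$, and let $\nu$ be the norm from Proposition \ref{prop:invariant}. By finite representability, \eqref{eq:HYfinite} also holds for functions with values in $(V,\nu)$.

{\em Step 1}: For $c:\Z_m^l\to\C$ and $v\in V$ put
\[(c\otimes v)(a_1,a_2,\dots)=c(a_1,\dots,a_l)\,v(a_{l+1},a_{l+2},\dots).\]
If $\delta_a$ is the indicator function of a point $a\in\Z_m^l$, then $\nu(\delta_a\otimes v)=\nu(v)$ by invariance. In particular, $\nu(c\otimes v)\leq\|c\|_{\ell^1}\nu(v)$. We claim that for every admissible $s$,
\begin{align}
\nu(c\otimes v)&\leq C_s\|c\|_{\ell^s}\,\nu(v),\label{eq:upper}\\
\|\F c\|_{L^{s'}}\,\nu(\one_{\Z_m^l}\otimes v)&\leq C_s\,m^{l/s}\,\nu(c\otimes v).\label{eq:lower}
\end{align}
For \eqref{eq:upper}, apply \eqref{eq:HYfinite} to $f(a)=c(a)\,\delta_a\otimes v$. Each $\F f(b)$ is a modulation of $c\otimes v$. For \eqref{eq:lower}, apply it to $f(a)=c(\cdot+a)\otimes v$. Now each $f(a)$ is a translate of $c\otimes v$, and $\F f(b)$ equals $\F c(b)$ times a modulation of $\one_{\Z_m^l}\otimes v$.

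{\em Step 2}: Fix $\delta>0$. Let $c_1=\one_H$, and let $c_2,\dots,c_d$ be a $\delta$-net in the unit sphere of $\ell^1(H)$. After relabelling the coordinates, we may view the elements of $G_\infty$ as finitely supported arrays $a:\{1,\dots,d\}\times\N\to H$. Let $\rho_ia$ be the array obtained by deleting the entry $a(i,1)$ and shifting the rest of the $i$-th row one place to the left. Define linear operators on $V$ by
\[(T_iv)(a)=c_i(a(i,1))\,v(\rho_ia),\qquad1\leq i\leq d.\]
They commute, since they act on different rows. The function $T_i^lv$ differs from $c_i^{\otimes l}\otimes v$ by a finite permutation of the coordinates, so
\[\nu(T_i^lv)=\nu(c_i^{\otimes l}\otimes v).\]
In particular, each $T_i$ extends to a bounded operator on the completion of $(V,\nu)$. Since $\nu(T_1^lu_0)=\nu(u_{nl})\geq m^{nl/r}$, the spectral radius of $T_1$ is at least $m^{n/r}$.

By Lemma \ref{lem:joint} there are $\lambda_i\in\C$ with $|\lambda_1|\geq m^{n/r}$, and $v_k\in V$ with $\nu(v_k)=1$, such that
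\[\lim_{k\to\infty}\nu(c_i^{\otimes l}\otimes v_k)=|\lambda_i|^l,\qquad1\leq i\leq d,\ \ l\geq1.\]

{\em Step 3}: Apply \eqref{eq:upper} and \eqref{eq:lower} to $c_i^{\otimes l}$ and $v_k$, and let $k\to\infty$. This gives
\[|\lambda_i|^l\leq C_s\|c_i\|_{\ell^s}^l,\qquad\|\F c_i\|_{L^{s'}}^l\,m^{nl/r}\leq C_s\,m^{nl/s}|\lambda_i|^l.\]
We take $l$-th roots, let $l\to\infty$, and then let $s\uparrow r$ (if $r=1$ we take $s=1$). The constant $C_s$ disappears, and we obtain
\[\|\F c_i\|_{L^{r'}}\leq|\lambda_i|\leq\|c_i\|_{\ell^r}.\]

Fix $k$ such that $|\nu(c_i\otimes v_k)-|\lambda_i||\leq\delta$ for all $i$. The three expressions $\|\F c\|_{L^{r'}}$, $\nu(c\otimes v_k)$ and $\|c\|_{\ell^r}$ are seminorms bounded by $\|c\|_{\ell^1}$. Therefore, for all $c:H\to\C$,
\[\|\F c\|_{L^{r'}}-3\delta\|c\|_{\ell^1}\leq\nu(c\otimes v_k)\leq\|c\|_{\ell^r}+3\delta\|c\|_{\ell^1}.\]
Moreover, $\|c\|_{\ell^1}\leq m^n\|\F c\|_{L^{r'}}\leq m^n\|c\|_{\ell^r}$. So if $\delta$ is small enough, an almost isometric copy in $X$ of the vectors $\delta_a\otimes v_k$, $a\in H$, satisfies \eqref{eq:finite} after normalization.
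\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r=r(X)$, and fix $N$ and $\lambda>1$. For primes $m>N$ we regard $c\in\C^N$ as a function on $\Z_m$ supported in $\{1,\dots,N\}$. By Proposition \ref{prop:exponent}(2) and Riemann sums,
\[\|c\|_{\ell^{r_m}}\to\|c\|_{\ell^r},\qquad\|\F c\|_{L^{r_m'}(\Z_m)}\to\Big\|\sum_{n=1}^Nc_n\chi(n\,\cdot)\Big\|_{L^{r'}(\T)}\qquad(m\to\infty).\]
These are norms on a fixed finite-dimensional space, so the convergence is uniform on its unit sphere. Apply Theorem \ref{thm:finite} with $n=1$, constant $\lambda^{1/2}$ and $m$ large. After normalization, $x_1,\dots,x_N$ is an $(r,\lambda)$-Hausdorff--Young system.

This proves the first assertion, and with it $(1)\Rightarrow(2)$. The implication $(2)\Rightarrow(3)$ is trivial. If $x_1,\dots,x_N$ is an $(r,\lambda)$-Hausdorff--Young system, then $\|x_n\|\leq1$, and for all $t$,
\[\Big\|\sum_{n=1}^N\chi(nt)x_n\Big\|\geq\lambda^{-1}\|D_N\|_{L^{r'}(\T)}\gtrsim N^{1/r}.\]
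This gives $(3)\Rightarrow(4)$. Finally, (4) and Fourier type $s_1$ imply $N^{1/s}\lesssim N^{1/s_1}$. Hence $s_1\leq s$, which is (1).
\end{proof}

\section{Applications}

We first compare $r(X)$ with type and cotype, and then turn to interpolation.

\subsection{Type, cotype and Fourier type}

Bourgain's theorem was not used above. We recover it, without Bourgain's quantitative bound, as the case $r=1$ of Theorem \ref{thm:main}.

\begin{corollary}[Bourgain \cite{Bou82,Bou88}]
If $p(X)>1$, then $r(X)>1$.
\end{corollary}
\begin{proof}
If $r(X)=1$, then $X$ contains $(1,2)$-Hausdorff--Young systems $(x_n)$ of every length. By Sidon's inequality for lacunary series, $x_2,x_4,\dots,x_{2^l}$ is equivalent to the unit vector basis of $\ell^1_l$, uniformly in $l$. So $p(X)=1$.
\end{proof}

The first part of the next result is known (see \cite[Section 13.1]{HNVW3}), and we only indicate how it follows from the above. The construction in the second part is elementary and may be known as well.

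\begin{proposition}\label{prop:triples}
Let $1<p\leq2\leq q<\infty$.
\begin{enumerate}[$(1)$]
\item If $X$ has type $p$ and cotype $q$, then $\frac1{r(X)}\leq\frac12+\frac1p-\frac1q$.
\item Let $r\in(1,2]$ satisfy
\[\max\Big\{\frac1p,\frac1{q'}\Big\}\leq\frac1r\leq\frac12+\frac1p-\frac1q.\]
Then there is a UMD space $X$ of type $p$, cotype $q$ and Fourier type $r$ such that $p(X)=p$, $q(X)=q$ and $r(X)=r$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1): We may assume that $X$ is infinite-dimensional. Take $(x_a)_{a\in\Z_m}$ from Theorem \ref{thm:finite} with $\lambda=2$, and put $y_b=\sum_a\chi(ab/m)x_a$. Then $\|x_a\|\leq1$ and $\|y_b\|\geq\frac12m^{1/r_m}$. For independent standard complex Gaussian variables $\gamma_a$, the sums $\sum_b\gamma_by_b$ and $m^{1/2}\sum_a\gamma_ax_a$ have the same law. Hence $m^{1/q+1/r_m}\lesssim m^{1/2+1/p}$, and we let $m\to\infty$.

(2): If $r=2$, take $X=\ell^2$. Otherwise put
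\[\alpha=\tfrac1p-\tfrac12,\qquad\beta=\tfrac12-\tfrac1q,\qquad\phi=\tfrac1r-\tfrac12,\qquad\theta=\tfrac\beta{\alpha+\beta}.\]
Since $\phi\leq\alpha+\beta$, we have $(1-\theta)\phi\leq\alpha$ and $\theta\phi\leq\beta$. Embed $\ell^r(\Z)$ into $L^{r'}(\T)$ by Fourier series, and let
\[Y=[\ell^r(\Z),L^{r'}(\T)]_\theta,\]
which is read as the endpoint space if $\theta\in\{0,1\}$.

By interpolation, $Y$ is a UMD space of Fourier type $r$. The endpoint spaces have type $r$ and $2$, so $Y$ has the type whose reciprocal is $\frac12+(1-\theta)\phi\leq\frac1p$. In the same way $Y^*=[\ell^{r'}(\Z),L^r(\T)]_\theta$ has the type whose reciprocal is $\frac12+\theta\phi\leq\frac1{q'}$. Thus $Y$ has type $p$ and cotype $q$. The inclusions $\ell^r(\Z)\subseteq Y\subseteq L^{r'}(\T)$ are contractive, so the unit vectors of $Y$ form $(r,1)$-Hausdorff--Young systems, and $r(Y)=r$. The space $X=Y\oplus\ell^p\oplus\ell^q$ has all the required properties.
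\end{proof}

\subsection{Embedding of interpolation spaces}

The first part of the following theorem is Peetre's result \cite{Pee69}. The second part is its converse.

\begin{theorem}\label{thm:Peetre}
Let $X$ be an infinite-dimensional Banach space.
\begin{enumerate}[$(1)$]
\item If $1\leq s<r(X)$, then \eqref{eq:Peetre} holds for every couple of spaces isomorphic to closed subspaces of $X$.
\item There are a closed subspace $Y$ of $X$ and a couple $(X_0,X_1)$ with the following properties. Both $X_0$ and $X_1$ are isometric to $Y$, the space $X_1$ is densely embedded in $X_0$, and both embeddings in \eqref{eq:Peetre} fail for all $\theta\in(0,1)$ and all $s>r(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of $(2)$]
Let $r=r(X)$. The implicit constants below may depend on $\theta$ and $s$, but not on $N\geq2$.

{\em Step 1}: Let $z_1,\dots,z_N$ be a basis of a normed space $F$ such that
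\begin{equation}\label{eq:basis}
\kappa^{-1}\|d\|_{\ell^\infty}\leq\Big\|\sum_nd_nz_n\Big\|\leq\|d\|_{\ell^1}.
\end{equation}
Define $Az_n=2^nz_n$. Let $F_0=F$, and let $F_1$ be $F$ with the norm $\|A\cdot\|$. Put $z=\sum_n2^{-\theta n}z_n$. The couples $(\ell^1,\ell^1(2^n))$ and $(\ell^\infty,\ell^\infty(2^n))$ both have the real interpolation space $\ell^s(2^{\theta n})$ (see \cite[Theorem 5.6.1]{BL76}). So \eqref{eq:basis} gives
\begin{equation}\label{eq:real}
\kappa^{-1}N^{1/s}\lesssim\|z\|_{(F_0,F_1)_{\theta,s}}\lesssim N^{1/s},\qquad1\leq s\leq\infty.
\end{equation}
The holomorphic function $w\mapsto\sum_n2^{-wn}z_n$ shows that
\begin{equation}\label{eq:complex}
\|z\|_{[F_0,F_1]_\theta}\leq\sup_{t\in\T}\Big\|\sum_n\chi(nt)z_n\Big\|.
\end{equation}
We now let $F$ be the span of an $(r,2)$-Hausdorff--Young system $x_1,\dots,x_N$, and make two choices of basis.

{\em Step 2}: Take $z_n=x_n$. Then \eqref{eq:basis} holds with $\kappa=2$. Let $g(w)=\sum_ng_n(w)x_n$ be bounded and continuous on the strip $0\leq\operatorname{Re}w\leq1$ and holomorphic in its interior, with $g(\theta)=z$. Put
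\[\tilde g(w)=\sum_n2^{wn}g_n(w)\chi(n\,\cdot)\in L^{r'}(\T).\]
The factors $2^{itn}$ act as a translation on $\T$. Hence $\|\tilde g(j+it)\|_{L^{r'}}\leq2\|g(j+it)\|_{F_j}$ for $j=0,1$. Since $\tilde g(\theta)=D_N$, the three lines theorem gives $\|z\|_{[F_0,F_1]_\theta}\gtrsim N^{1/r}$. By \eqref{eq:real},
\begin{equation}\label{eq:ratio1}
\frac{\|z\|_{[F_0,F_1]_\theta}}{\|z\|_{(F_0,F_1)_{\theta,s}}}\gtrsim N^{\frac1r-\frac1s}.
\end{equation}

{\em Step 3}: Take $z_n=N^{-1/r}\sum_{a=1}^N\chi(-an/N)x_a$, so that $\|z_n\|\leq1$. Write $\sum_nd_nz_n=\sum_ac_ax_a$ and $Q(t)=\sum_ac_a\chi(at)$. Then $Q(n/N)=N^{1/r'}d_n$ and $Q=Q*D_N$. By Facts \ref{facts}(c),
\[N^{1/r'}|d_n|\leq\|Q\|_{L^{r'}}\|D_N\|_{L^r}\lesssim N^{1/r'}\log N\,\Big\|\sum_ld_lz_l\Big\|.\]
So \eqref{eq:basis} holds with $\kappa\lesssim\log N$. For $d_n=\chi(nt)$ we have $c_a=N^{-1/r}D_N(t-a/N)$, and therefore $\|\sum_n\chi(nt)z_n\|\leq\|c\|_{\ell^r}\lesssim N^{1/r'}\log N$. By \eqref{eq:real} and \eqref{eq:complex},
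\begin{equation}\label{eq:ratio2}
\frac{\|z\|_{(F_0,F_1)_{\theta,s'}}}{\|z\|_{[F_0,F_1]_\theta}}\gtrsim\frac{N^{\frac1r-\frac1s}}{(\log N)^2}.
\end{equation}

{\em Step 4}: Every closed subspace of finite codimension in $X$ has the same Fourier types as $X$. By Theorem \ref{thm:main} and Mazur's construction of basic sequences, we can choose $(r,2)$-Hausdorff--Young systems of lengths $l=2,3,\dots$ whose spans $F^{(l)}$ form a Schauder decomposition of a closed subspace $Y$, with coordinate projections $\|P_l\|\leq4$.

Let $A_l$ be the operator on $F^{(l)}$ from Step 2 if $l$ is even, and the one from Step 3 if $l$ is odd. With $\delta_l=2^{-l}/\|A_l^{-1}\|$, put
\[B=\sum_l\delta_lA_l^{-1}P_l.\]
This is a bounded injective operator on $Y$ with dense range. Let $X_0=Y$, and let $X_1=B(Y)$ with the norm $\|By\|_{X_1}=\|y\|$.

The projections $P_l$ commute with $B$, so they have norm at most $4$ on both $X_0$ and $X_1$. On $F^{(l)}$ the norm of $X_1$ is $\delta_l^{-1}\|A_l\cdot\|$. Hence on $F^{(l)}$ the real and complex interpolation norms of $(X_0,X_1)$ agree, up to a factor $4$, with $\delta_l^{-\theta}$ times those of the couple in Step 1. For $s>r$ the ratios in \eqref{eq:ratio1} and \eqref{eq:ratio2} are unbounded, so both embeddings fail.
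\end{proof}

We can now answer \cite[Problem 5.8]{VW15} and find the correct exponents.

\begin{corollary}\label{cor:VW}
Let $\theta\in(0,1)$.
\begin{enumerate}[$(1)$]
\item For every $s>1$, the first embedding in \eqref{eq:Peetre} fails for some couple of spaces of type $2$, and the second fails for some couple of spaces of cotype $2$.
\item Let $1<p\leq2\leq q<\infty$ and $\frac1\rho=\min\{1,\frac12+\frac1p-\frac1q\}$. If $1\leq s<\rho$, then \eqref{eq:Peetre} holds for all couples of spaces of type $p$ and cotype $q$. If $s>\rho$, then both embeddings fail for some couple of UMD spaces of type $p$ and cotype $q$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), apply Theorem \ref{thm:Peetre}(2) to $X=\ell^q$ with $2\leq q<\infty$ and $q'<s$, and to $X=\ell^1$. The positive part of (2) follows from Proposition \ref{prop:triples}(1) and Peetre's theorem. For the negative part, choose $r>1$ with $\rho\leq r<s$ and $r\leq\min\{p,q'\}$. Then apply Theorem \ref{thm:Peetre}(2) to the space from Proposition \ref{prop:triples}(2).
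\end{proof}

In particular, if $\frac1p-\frac1q\geq\frac12$, then type $p$ and cotype $q$ together guarantee no exponent $s>1$ which is independent of the couple. For $L^q$-spaces the negative answer to the problem can also be seen directly, on a standard example.

\begin{example}
Let $X$ be the Hardy space $H^q(\T)$ with $1<q<\infty$, and let $A\chi(n\,\cdot)=2^n\chi(n\,\cdot)$. By the theorem of M.~Riesz, $A$ is sectorial. Its imaginary powers are translations, so $[X,D(A)]_\theta=D(A^\theta)$. As in \eqref{eq:real}, the space $(X,D(A))_{\theta,s}$ consists of the functions with coefficients in $\ell^s(2^{\theta n})$. Thus for $s=2$ the embeddings in \eqref{eq:Peetre} amount to $H^2\subseteq H^q$ and $H^q\subseteq H^2$. The first is false for $q>2$, when $X$ has type $2$. The second is false for $q<2$, when $X$ has cotype $2$. So the $H^\infty$-calculus in \cite[Theorem 5.6]{VW15} cannot be replaced by bounded imaginary powers.
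\end{example}

Theorem \ref{thm:Peetre} does not decide what happens at $s=r(X)$ when this supremum is not attained. Our method also gives no information on complementation, which suggests the following question.

\begin{problem}
Let $1<r=r(X)<2$. Does the Fourier series operator $\ell^r(\Z)\to L^{r'}(\T)$ factor through an ultrapower of $X$? By Theorem \ref{thm:main} it factors through a subspace of one.
\end{problem}

\begin{thebibliography}{99}

\bibitem{AM85} D.~Amir and V.~D.~Milman, \emph{A quantitative finite-dimensional Krivine theorem}, Israel J. Math. 50 (1985), 1--12.

\bibitem{AN11} G.~Aubrun and I.~Nechita, \emph{The multiplicative property characterizes $\ell_p$ and $L_p$ norms}, Confluentes Math. 3 (2011), 637--647.

\bibitem{BS88} C.~Bennett and R.~Sharpley, \emph{Interpolation of Operators}, Academic Press, 1988.

\bibitem{BL76} J.~Bergh and J.~L\"ofstr\"om, \emph{Interpolation Spaces. An Introduction}, Springer, 1976.

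\bibitem{BLM13} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{Bou82} J.~Bourgain, \emph{A Hausdorff--Young inequality for $B$-convex Banach spaces}, Pacific J. Math. 101 (1982), 255--262.

\bibitem{Bou88} J.~Bourgain, \emph{Vector-valued Hausdorff--Young inequalities and applications}, in: Geometric Aspects of Functional Analysis (1986/87), Lecture Notes in Math. 1317, Springer, 1988, 239--249.

\bibitem{Cop94} D.~Coppersmith, \emph{An approximate Fourier transform useful in quantum factoring}, IBM Research Report RC 19642, 1994.

\bibitem{DV21} O.~Dominguez and M.~Veraar, \emph{Extensions of the vector-valued Hausdorff--Young inequalities}, Math. Z. 299 (2021), 373--425.

\bibitem{GKKT98} J.~Garc\'ia-Cuerva, K.~S.~Kazarian, V.~I.~Kolyada and J.~L.~Torrea, \emph{Vector-valued Hausdorff--Young inequality and applications}, Russian Math. Surveys 53 (1998), 435--513.

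\bibitem{GKT96} J.~Garc\'ia-Cuerva, K.~S.~Kazarian and J.~L.~Torrea, \emph{On the Fourier type of Banach lattices}, in: Interaction between Functional Analysis, Harmonic Analysis, and Probability, Dekker, 1996, 169--179.

\bibitem{GW03} M.~Girardi and L.~Weis, \emph{Operator-valued Fourier multiplier theorems on $L_p(X)$ and geometry of Banach spaces}, J. Funct. Anal. 204 (2003), 320--354.

\bibitem{HNVW1} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach Spaces, Volume I}, Springer, 2016.

\bibitem{HNVW2} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach Spaces, Volume II}, Springer, 2017.

\bibitem{HNVW3} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach Spaces, Volume III}, Springer, 2023.

\bibitem{KLW23} N.~J.~Kalton, E.~Lorist and L.~Weis, \emph{Euclidean structures and operator theory in Banach spaces}, Mem. Amer. Math. Soc. 288 (2023).

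\bibitem{Kri76} J.-L.~Krivine, \emph{Sous-espaces de dimension finie des espaces de Banach r\'eticul\'es}, Ann. of Math. 104 (1976), 1--29.

\bibitem{Kwa72} S.~Kwapie\'n, \emph{Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients}, Studia Math. 44 (1972), 583--595.

\bibitem{Lem81} H.~Lemberg, \emph{Nouvelle d\'emonstration d'un th\'eor\`eme de J.-L.~Krivine sur la finie repr\'esentation de $\ell_p$ dans un espace de Banach}, Israel J. Math. 39 (1981), 341--348.

\bibitem{Mau03} B.~Maurey, \emph{Type, cotype and $K$-convexity}, in: Handbook of the Geometry of Banach Spaces, Vol.~2, North-Holland, 2003, 1299--1332.

\bibitem{MP76} B.~Maurey and G.~Pisier, \emph{S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach}, Studia Math. 58 (1976), 45--90.

\bibitem{Pee69} J.~Peetre, \emph{Sur la transformation de Fourier des fonctions \`a valeurs vectorielles}, Rend. Sem. Mat. Univ. Padova 42 (1969), 15--26.

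\bibitem{PW98} A.~Pietsch and J.~Wenzel, \emph{Orthonormal Systems and Banach Space Geometry}, Cambridge University Press, 1998.

\bibitem{SW06} J.~Su\'arez and L.~Weis, \emph{Interpolation of Banach spaces by the $\gamma$-method}, in: Methods in Banach Space Theory, Cambridge University Press, 2006, 293--306.

\bibitem{VW15} M.~Veraar and L.~Weis, \emph{Estimates for vector-valued holomorphic functions and Littlewood--Paley--Stein theory}, Studia Math. 228 (2015), 73--99.

\bibitem{WW96} L.~Weis and V.~Wrobel, \emph{Asymptotic behavior of $C_0$-semigroups in Banach spaces}, Proc. Amer. Math. Soc. 124 (1996), 3663--3671.

\end{thebibliography}

\end{document}
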